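\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\M{{\mathcal M}}
\def\cC{{\mathcal C}}
\def\cR{{\mathcal R}}
\def\cT{{\mathcal T}}
\def\one{{\mathbf 1}}
\def\la{\langle}
\def\ra{\rangle}
\def\les{\lesssim}
\def\gtr{\gtrsim}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Dispersion on manifolds with conical ends]{A necessary and sufficient condition for the dispersive estimate on manifolds with conical ends and hyperbolic trapping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\M$ be a Riemannian manifold of dimension $n\ge2$ with finitely many asymptotically conical ends and a hyperbolic trapped set. No symmetry is assumed. For $n\ge3$ we impose a nondegeneracy condition on Jacobi fields. We prove that
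\[
\|e^{it\Delta}\|_{L^1(\M)\to L^\infty(\M)}\le C|t|^{-n/2},\qquad t\ne0,
\]
holds if and only if the Jacobian of the exponential map is bounded away from zero and the topological pressure $P(1/2)$ of the trapped set is negative. In that case the wave evolution also disperses at the Euclidean rate, without loss of derivatives. On an arbitrary nonpositively curved surface with conical ends, the estimate holds exactly when no trapped geodesic is flat and the trapped set has dimension less than two. The proof rests on

\noindent (A) a Hadamard parametrix in which each ray is stopped as soon as it becomes outgoing, together with a scattering analysis of the sources that this creates;

\noindent (B) oscillatory integral bounds for almost convex phases with one degenerate direction.
\end{abstract}

\maketitle

\section{Introduction}

We work with the following manifolds.

\begin{defi}\label{def:ends}
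A complete connected Riemannian manifold $(\M,g)$ of dimension $n=d+1\ge2$ has \emph{conical ends} if the complement of a compact set is of the form $(r_1,\infty)\times\Omega$, with $\Omega$ closed and possibly disconnected, and
\[
g=dr^2+r^2h(r),\qquad \partial_r^k\big(h(r)-h_\infty\big)=O(r^{-\rho-k})\ \text{ in }C^\infty(\Omega)\quad\forall\,k\ge0,
\]
for some metric $h_\infty$ and some $\rho>0$. The \emph{limiting cone} is $(0,\infty)\times\Omega$ with the metric $dr^2+r^2h_\infty$.
\end{defi}

Schlag, Soffer and Staubach \cite{SSS1,SSS2} studied warped products with two such ends. They obtained sharp decay for data in a fixed angular mode, with constants that grow rapidly with the mode. In \cite{SSS2} they asked for an analogue on manifolds where variables do not separate, such as three cones glued together or two planes joined by several necks. We take up this question for arbitrary data and the unweighted estimate
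\begin{equation}\label{eq:disp}
\|e^{it\Delta}f\|_{L^\infty(\M)}\le C|t|^{-n/2}\|f\|_{L^1(\M)}.
\end{equation}

The answer is stated in terms of the geodesic flow. Geodesics have unit speed, and Jacobi fields are normal. For a geodesic segment $\gamma:y\to x$ of length $\ell_\gamma$, put
\[
\Theta_\gamma=|\det d\exp_y(\ell_\gamma\dot\gamma(0))|,\qquad J_\gamma=\ell_\gamma^d\,\Theta_\gamma .
\]
The trapped set $K\subset S\M$ consists of the vectors whose whole orbit is bounded. It is compact. If $K$ is uniformly hyperbolic, with unstable Jacobian $J^u_T$ at time $T$, then
\[
P(1/2)=\sup_{\eps>0}\,\limsup_{T\to\infty}\frac1T\log\,\sup_E\sum_{v\in E}J_T^u(v)^{-1/2},
\]
where $E$ runs over the $(\eps,T)$-separated subsets of $K$. We allow $K=\emptyset$, in which case $P(1/2)=-\infty$.

\begin{defi}\label{def:nondeg}
For $n\ge3$ we call $\M$ \emph{nondegenerate} if, along each complete geodesic of $\M$ or of the limiting cone, the bounded Jacobi fields form a space of dimension at most one, and of dimension zero when the geodesic is bounded in one time direction.
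\end{defi}

\begin{thm}\label{thm:main}
Let $\M$ have conical ends and a hyperbolic trapped set. If $n\ge3$, assume that $\M$ is nondegenerate. Then the following are equivalent:
\begin{enumerate}
\item[(a)] \eqref{eq:disp} holds for all $t\ne0$;
\item[(b)] \eqref{eq:disp} holds for $0<t\le1$;
\item[(c)] $\sup_{x,y\in\M}\sum_{\gamma:y\to x}\Theta_\gamma^{-1/2}<\infty$;
\item[(d)] $\inf_\gamma\Theta_\gamma>0$ and $P(1/2)<0$.
\end{enumerate}
If they hold, then for $\beta\in C_c^\infty((\frac12,2))$, all $\Lambda>0$ and all $t\in\R$,
\begin{equation}\label{eq:wave}
\big\|e^{it\sqrt{-\Delta}}\beta(\sqrt{-\Delta}/\Lambda)\big\|_{L^1\to L^\infty}\le C\Lambda^n(1+\Lambda|t|)^{-\frac{n-1}2}.
\end{equation}
The implication {\rm(b)$\Rightarrow$(c)} is valid on every manifold with conical ends.
\end{thm}

In nonpositive curvature $\Theta\ge1$, and a bounded Jacobi field is parallel and spans a plane of zero curvature with $\dot\gamma$. Hence, if $\M$ is negatively curved and $h_\infty$ has sectional curvatures below $1$, the theorem applies, and \eqref{eq:disp} is equivalent to $P(1/2)<0$. For nonpositively curved surfaces no further hypothesis is needed.

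\begin{cor}\label{cor:surf}
Let $\M$ be a nonpositively curved surface with conical ends. Then \eqref{eq:disp} holds for all $t\ne0$ if and only if the curvature does not vanish identically along any trapped geodesic and $\dim_HK<2$.
\end{cor}

Here are some examples. Take a convex co-compact hyperbolic surface whose limit set has dimension $\delta_\Gamma$. In each funnel $ds^2+\cosh^2\!s\,d\theta^2$, replace $\cosh s$ by a convex function that equals it near $s=0$ and is eventually linear. The ends become cones with any prescribed angles, and $\dim_HK=1+2\delta_\Gamma$. So \eqref{eq:disp} holds exactly when $\delta_\Gamma<\frac12$. Both alternatives occur for three cones glued together, and both occur for two Euclidean ends joined by any number $k\ge2$ of necks.

Next take the warped product of \cite{SSS2} with profile $\sqrt{1+x^2}$ over a closed $d$-manifold of constant curvature $-a^2<0$. The flow on the neck has entropy $(d-1)a$. Its unstable exponents are $a$, with multiplicity $d-1$, and $1$. Thus \eqref{eq:disp} holds exactly when $(d-1)a<1$, although each angular mode decays for every $a$.

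Finally, \eqref{eq:disp} always fails if $n\ge3$ and $\M$ has at least two ends, one of them simply connected. Indeed, (c) excludes conjugate points, so the universal cover would be $\R^n$, which has only one end.

The pressure condition goes back to Ikawa \cite{Ik}. Nonnenmacher and Zworski \cite{NZ} derived resolvent bounds from it. Burq, Guillarmou and Hassell \cite{BGH} used it to prove lossless Strichartz estimates on asymptotically conic manifolds, through a frequency localized dispersive bound on logarithmic time scales. Bouclet and Mizutani \cite{BM} made these estimates global in time for $n\ge3$. The paper \cite{BGH} also proves $L^1\to L^\infty$ decay on convex co-compact hyperbolic manifolds with $\delta_\Gamma<d/2$, by summing an explicit kernel over the group. For conical geometries the closest pointwise results are those of Jia and Zhang \cite{JZ1,JZ2}, who treat exact cones and nontrapping manifolds of dimension $n\ge3$. On surfaces the pressure condition has turned out to be unnecessary for spectral gaps \cite{BD} and for lossless Strichartz estimates on bounded time intervals \cite{HSTZ,Zh}. Theorem~\ref{thm:main} shows that for \eqref{eq:disp} it is the exact threshold.

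The reason is simple. Each geodesic from $y$ to $x$ contributes a wave of size $t^{-n/2}\Theta_\gamma^{-1/2}$, and at suitable times any finite number of these waves are almost in phase. This gives the necessity of (c). The converse is harder, because the sum over geodesics does not approximate the kernel uniformly. Once the distance from the compact part is large compared with the frequency, the waves are diffracted as they are at the edge of a shadow.

Some cases remain open. We do not treat degenerate manifolds in dimension $n\ge3$; certain nontrapping ones, including $\R^n$, are covered by \cite{JZ2}. We do not know whether (c) forces hyperbolicity on surfaces whose curvature changes sign. We also make no claim about the necessity of (d) for \eqref{eq:wave}, or about the accelerated weighted decay found in \cite{SSS2}.

\section{The setup and an outline of the argument}\label{sec:setup}

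Write $H=-\Delta$ and $R(\lambda)=(H-(\lambda+i0)^2)^{-1}$. The pairing $\la u,v\ra=\int uv$ is bilinear. Fix a smooth nondecreasing function $\zeta$ with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[\frac32,\infty)$.

After shrinking the metric by a constant factor, the product structure holds on $r\ge\frac18$, and $h(r)-h_\infty$ is $O(\delta_0r^{-\rho})$ there together with two derivatives in $r\partial_r$ and along $\Omega$. Here $\delta_0$ is as small as we wish. We extend $r$ smoothly to the rest of $\M$, with values in $[\frac1{16},\frac18]$ and $|\nabla r|\le1$. The \emph{core} is $\cC=\{r\le1\}$. The balls $B(z,c\,r(z))$, rescaled by $r(z)^{-1}$, have uniformly bounded geometry.

Along a geodesic in $r\ge\frac18$ put $\vartheta=(1-\dot r^2)^{1/2}$. Then $\ddot r=(1+O(\delta_0))\vartheta^2/r$, and so $(r^2)''\ge1$. Every geodesic segment $\gamma$ therefore consists of an incoming arc on which $r$ decreases, an arc in $\cC$, and an outgoing arc on which $r$ increases. Any of them may be empty. We denote the length of the arc in $\cC$ by $T_\gamma$.

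Let $\cR=\mathrm{Rm}(\cdot,\dot\gamma)\dot\gamma$. The curvature tensor of a cone annihilates $\partial_r$, so $|\cR|\les r^{-2}(\vartheta^2+\delta_0r^{-\rho})$ in the ends. On an incoming or outgoing arc, let $r_0,\vartheta_0$ be the values at the inner endpoint, and let $s$ be arclength from that point. Then
\begin{equation}\label{eq:arc}
s\les r,\qquad \vartheta\le\vartheta_0(r_0/r)^{3/4},\qquad \int s|\cR|\,ds\les\vartheta_0^2+\delta_0 .
\end{equation}
Such an arc spends time $O(b)$ in $\{r\sim b\}$, and its radial projection to $\partial\cC$ has bounded length. Since $1-|\dot r|\le\vartheta^2$, we also obtain
\begin{equation}\label{eq:length}
|\ell_\gamma-r(y)|\les r(z)+T_\gamma\qquad\text{for }\gamma:y\to z.
\end{equation}

A dyadic decomposition gives $\|u\|_{n/(n-1)}\les\|\nabla u\|_1+\|u/r\|_1$ for $u\in C_c^\infty$. The last term is $\les\|\nabla u\|_1$, because $\operatorname{div}\partial_r\gtr1/r$ in the ends and the Poincar\'e inequality holds on $\cC$. Nash's argument now yields $\|e^{-sH}\|_{1\to\infty}\les s^{-n/2}$, whence
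\begin{equation}\label{eq:mult}
\|F(\sqrt H/\Lambda)\|_{1\to\infty}\les\Lambda^n\sup_\lambda\la\lambda\ra^{2n}|F(\lambda)|.
\end{equation}
Balls of radius $s$ have volume $O(s^n)$. By \eqref{eq:mult} and finite propagation speed, $\psi(\sqrt H/\Lambda)$ is therefore bounded on $L^1$, uniformly in $\Lambda$, for each even Schwartz function $\psi$.

In Section~\ref{sec:flow} we prove (b)$\Rightarrow$(c)$\Rightarrow$(d), and we show that (d) is equivalent to
\begin{equation}\label{eq:E}
\inf_\gamma\Theta_\gamma>0,\qquad Z(T):=\sup_{x,y\in\cC}\ \sum_{\gamma:y\to x,\ \ell_\gamma\ge T}J_\gamma^{-1/2}\les e^{-cT}\quad(T\ge1).
\end{equation}
The remaining sections prove the following kernel bound. Put $\kappa(s)=\min(s,1/s)$.

\begin{prop}\label{prop:kernel}
Let $\M$ be as in Theorem~\ref{thm:main} and assume \eqref{eq:E}. Let $(\Phi(\lambda),\alpha)$ be $(\lambda^2,\frac n2)$ or $(\lambda,\frac d2)$, and suppose that $\nu:=|t|\Phi(\Lambda)\ge1$. If $r(x_0)\le r(y_0)$, then the kernel of $e^{-it\Phi(\sqrt H)}\beta(\sqrt H/\Lambda)$ at $(x_0,y_0)$ is bounded by a constant times
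\begin{equation}\label{eq:goal}
\Lambda^n\nu^{-\alpha}\Big[\kappa\Big(\frac{\nu}{\la\Lambda\dist(x_0,y_0)\ra}\Big)+\kappa\Big(\frac{\nu}{\la\Lambda r(y_0)\ra}\Big)\Big].
\end{equation}
\end{prop}

This completes the proof of Theorem~\ref{thm:main}. The kernels are symmetric, and the frequencies with $\nu\les1$ are covered by \eqref{eq:mult}. So \eqref{eq:wave} follows at once. In the Schr\"odinger case $\Lambda^n\nu^{-\alpha}=|t|^{-n/2}$, and $\kappa(\nu/\la\Lambda D\ra)\les\nu^{-1}+\kappa(|t|\Lambda/D)$ has a bounded sum over the dyadic $\Lambda\ge|t|^{-1/2}$. This gives (a).

To prove the proposition we construct, in Section~\ref{sec:param}, a compactly supported function $w_y$ with $(H-\lambda^2)w_y=\delta_y+G_y$. It follows each ray from $y$ only until the ray is outgoing, and up to that point geometric optics is uniformly accurate. Formally,
\begin{equation}\label{eq:three}
R(\lambda;x,y)=w_y(x)-\la w_x,G_y\ra+\la G_x,R(\lambda)G_y\ra .
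\end{equation}
The second term contains the diffraction and is estimated in Section~\ref{sec:osc}. The third is harmless because outgoing waves do not return. This is the subject of Section~\ref{sec:scatter}.

\section{The geodesic flow on $\M$}\label{sec:flow}

We begin with necessity.

\begin{lem}
On any manifold with conical ends, {\rm(b)} implies {\rm(c)}.
\end{lem}

\begin{proof}
Let $\psi\in C_c^\infty(\R)$ be even, equal to $1$ near $0$, and nonincreasing on $[0,\infty)$. Put $\psi_k(s)=\psi(s/k)-\psi(ks)$. The operator $e^{-itH}\psi_k(2t\sqrt H)$ is an energy localized semiclassical propagator at time one, with Planck constant $t$. If $x\ne y$ is a regular value of $\exp_y$, the Van Vleck formula \cite{MF} gives its kernel, as $t\to0+$, in the form
\[
(4\pi it)^{-n/2}\Big(\sum_{\gamma:y\to x}i^{-m_\gamma}\psi_k(\ell_\gamma)\Theta_\gamma^{-1/2}e^{i\ell_\gamma^2/4t}+O(t)\Big).
\]
The sum is finite, and $m_\gamma$ is the Morse index. The operators $\psi_k(2t\sqrt H)$ are uniformly bounded on $L^1$. The sum is almost periodic in $1/t$, so (b) bounds it, for all real values of $1/t$, by a constant $C_1$ independent of $x,y,k$.

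Distinct geodesics of the same length arrive at $x$ with distinct velocities. Hence for almost every $x$ the lengths are distinct, and taking mean values gives $\Theta_\gamma^{-1/2}\le C_1$. By continuity this holds on the closure of the set of regular points of $\exp_y$. That set is thus open and closed. So there are no conjugate points, and $m_\gamma=0$. Now set $1/t=0$ in the sum and let $k\to\infty$. The case $x=y$ follows by Fatou's lemma.
\end{proof}

From now until the proof of Corollary~\ref{cor:surf}, $\M$ is as in Theorem~\ref{thm:main} and $\inf\Theta>0$. Each homotopy class of paths then contains exactly one geodesic, and it minimizes length in its class. For fixed $y$ we regard $\ell$, $J$ and $\Theta$ as functions of the other endpoint in the universal cover.

Fix a parallel normal frame along a geodesic. Let $D_a''+\cR D_a=0$, $D_a(a)=0$, $D_a'(a)=I$, so that the segment $[a,b]$ has $J(a,b)=\det D_a(b)$. For $a<t<b$ put $U_a=D_a'D_a^{-1}$ and $U_b=-D_b'D_b^{-1}$ at $t$. These are the normal Hessians at $\gamma(t)$ of the distances from $\gamma(a)$ and $\gamma(b)$. Reduction of order gives the classical identities
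\begin{gather}
(U_a+U_b)(t)^{-1}=\int_t^bD_a(t)D_a(s)^{-1}\big(D_a(t)D_a(s)^{-1}\big)^{\!\top}ds,\label{eq:J1}\\
D_a(b)=D_t(b)\,(U_a+U_b)(t)\,D_a(t),\qquad \partial_bU_b(t)=-\big(D_t(b)^{\!\top}D_t(b)\big)^{-1}.\label{eq:J2}
\end{gather}
Thus $U_a+U_b>0$, and each of these Hessians decreases as its centre recedes. Comparison with centres at distance $c\,r$ from $\gamma(t)$ yields
\begin{equation}\label{eq:ric}
-C/r\le U_a(t)\le (t-a)^{-1}+C/r .
\end{equation}
Let $T(s,t)$ be the time spent in $\cC$ between $s$ and $t$. The compactness argument in the next proof is modelled on Eberlein's \cite{Eb}.

\begin{lem}\label{lem:mono}
Every Jacobi field with $Y(0)=0$ satisfies
\[
|Y(s)|\les e^{-cT(s,t)}|Y(t)|,\qquad 0\le s\le t .
\]
\end{lem}

\begin{proof}
We first omit the exponential. By \eqref{eq:arc} there is $\vartheta_*>0$ such that $\int s|\cR|\,ds\le\frac14$ on every incoming or outgoing arc with $\vartheta_0\le\vartheta_*$. Call these arcs \emph{straight}. A geodesic splits into at most five pieces: a straight incoming arc starting at time $0$, an arc in $\cC$, a straight outgoing arc, and two arcs on which $\int ds/r\les1$. It suffices to treat $s,t$ in the same piece. On the last two pieces we use \eqref{eq:ric}.

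On a straight incoming arc, write $Y$ on $[0,t]$ as its linear interpolant plus the Dirichlet Green operator of $-\partial_s^2$ applied to $\cR Y$. This gives $\sup|Y|\le|Y(t)|+\frac14\sup|Y|$.

On a straight outgoing arc, Gronwall's inequality gives $\|D_s(t)-(t-s)I\|\le(t-s)/3$ for all $t>s$. With $t'=2t-s$ we get $(U_0+U_t)(s)\ge(U_t-U_{t'})(s)\gtr(t-s)^{-1}$. Then \eqref{eq:J2} shows that $|Y(t)|\gtr|Y(s)|$.

Suppose that the bound fails in $\cC$. Then there are fields $Y_j$ and times $s_j<t_j$ in the core arcs such that $|Y_j(s_j)|=1$, $|Y_j|\les1$ on $[0,t_j]$, and $Y_j(t_j)\to0$. By \eqref{eq:ric}, $t_j-s_j\to\infty$. Translate $s_j$ to $0$ and pass to a subsequence. We obtain a geodesic that stays in $\cC$ for positive times, and a field $Y\ne0$ that is bounded on $(-S,\infty)$, where $S=\lim s_j$.

If $S<\infty$, then $Y=D_{-S}\xi$. By \eqref{eq:J2} and \eqref{eq:ric}, $(D_{-S}^{\top}D_{-S})^{-1}$ is integrable at $+\infty$. By Cauchy--Schwarz so is $|Y|^{-2}$, which is absurd. Hence $Y$ is bounded on $\R$. For $n\ge3$ this contradicts nondegeneracy.

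Let $n=2$. Hyperbolicity excludes nonzero bounded fields on trapped geodesics, so $T(0,s_j)$ is bounded along the subsequence. Since $\Theta\le\frac43$ on straight arcs, \eqref{eq:ric} gives $\Theta(0,s_j)\les1$. Therefore $\Theta(0,s_j+\tau)\les|Y_j(s_j+\tau)|$ for $\tau\ge0$, and $\inf\Theta>0$ forces $|Y|\gtr1$ on $[0,\infty)$. A limit of forward translates of $Y$ is then a nonzero bounded field on a trapped geodesic. This is again a contradiction.

Finally, there is $T_0$ such that $|Y|$ at least doubles on every core interval of length $T_0$. Otherwise, by the bound just proved, $|Y|$ would be comparable to a constant on arbitrarily long core intervals. A limit at their midpoints would contradict hyperbolicity.
\end{proof}

Together with \eqref{eq:J1} and \eqref{eq:J2}, the lemma gives, for $a<t<b$,
\begin{equation}\label{eq:hess}
(U_a+U_b)(t)\gtr\frac1{b-t},\qquad\text{and}\qquad J(a,b)\gtr J(a,t)J(t,b)\ \text{ if }\gamma([t,b])\subset\cC .
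\end{equation}
It also shows that moving an endpoint by $\eps$ moves the whole geodesic by $O(\eps)$.

We call $\gamma:y\to z$ \emph{admissible} if $r(\gamma(t))\le C_0\,r(\gamma(s))$ whenever $s\le t$. Estimates may depend on $C_0$. Admissibility persists, with a larger constant, when $z$ is moved by $c\,r(z)$. Put $X=\nabla\ell$. The Hadamard coefficients are the smooth functions $u_j=\ell^{-j}\Theta^{-1/2}q_j$ on the universal cover, where
\begin{equation}\label{eq:transport}
q_0=1,\qquad Xq_j=\ell^{j-1}\Theta^{1/2}\Delta u_{j-1},\quad q_j(y)=0\quad(j\ge1).
\end{equation}

\begin{lem}\label{lem:symbol}
Let $\gamma:y\to z$ be admissible with $\ell_\gamma\gtr r(y)$. Then at $z$
\[
|\nabla^k\ell|\les r^{1-k},\quad|\nabla^k\log J|\les r^{-k}\quad(k\ge1),\qquad|\nabla^kq_j|\les\la T_\gamma\ra^jr^{-j-k}\quad(k\ge0).
\]
\end{lem}

\begin{proof}
Bounded geometry gives these bounds at $s_0=c\,r(y)$. We propagate them along $\gamma$, whose initial segments are all admissible. For $p>0$, admissibility implies
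\[
\int_0^{\ell}r(\gamma(s))^{-p-1}e^{-cT(s,\ell)}\,ds\les r(z)^{-p}.
\]
The field $X$ and the Jacobi fields vanishing at $y$ are invariant under the flow of $X$. Evaluate a covariant tensor $S$ on such fields and apply Lemma~\ref{lem:mono}. If $|S|\les r^{-p}$ at $s_0$ and $|\mathcal L_XS|\les r^{-p-1}$ along $\gamma$, it follows that every component of $S$ with at least one normal argument is $O(r^{-p})$. For $S=\nabla^kq$ the remaining component is $X^kq$.

The bound on $\nabla^2\ell$ is \eqref{eq:ric}. For $k\ge3$, differentiate $|\nabla\ell|^2=1$ $k$ times. This expresses $\mathcal L_X\nabla^k\ell$ as a sum of contractions of $\nabla^i\ell\otimes\nabla^{i'}\ell$ with $i+i'=k+2$, and of $\nabla^l\mathrm{Rm}\otimes\nabla^i\ell\otimes\nabla^{i'}\ell$ with $l+i+i'=k$. In both cases $1\le i,i'<k$. By induction this is $O(r^{-k})$. As $X^k\ell=0$, the first bound follows.

Consequently, for any function $q$,
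\[
\mathcal L_X\nabla^kq=\nabla^kXq+\sum_{1\le i<k}O(r^{i-k-1})\nabla^iq .
\]
Induction in $k$, applied to $X\log J=\Delta\ell$ and then to \eqref{eq:transport}, gives the other bounds for $k\ge1$. The bound on $q_j$ itself follows by integrating \eqref{eq:transport}, at the cost of one factor $\la T_\gamma\ra$.
\end{proof}

Geodesics with both endpoints in $\cC$ stay in $\cC$ and are admissible. Since $J$ is symmetric in the endpoints, we obtain \emph{bounded distortion}: moving the endpoints along paths of bounded length in $\cC$ changes $1+J$ by a bounded factor.

\begin{prop}
Condition {\rm(c)} implies \eqref{eq:E}, and \eqref{eq:E} is equivalent to {\rm(d)}.
\end{prop}

\begin{proof}
Assume (c). Then $Z(T)\les T^{-d/2}$. Cut a core geodesic of length in $[kT_0,(k+1)T_0)$ into $k$ equal pieces, and move the cut points by at most $1$ to a fixed finite subset of $\cC$. The resulting chain of $k$ geodesics determines the original one. By \eqref{eq:hess} and bounded distortion, the sum of $J^{-1/2}$ over all such geodesics with given endpoints is at most $(CZ(T_0-2))^k$. Taking $T_0$ large proves \eqref{eq:E}.

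To compare $Z$ with the pressure, consider core geodesics on $[0,t_j]$ with $t_j\to\infty$ and $\dot\gamma_j(t_j)\to v\in K$. By Lemma~\ref{lem:mono}, the graph of any limit of $U_0(t_j)$ consists of Jacobi fields bounded in the past. It is therefore the unstable space at $v$. So this space is the graph of a matrix $U^u(v)$, continuous in $v$, and $J_T^u\sim\exp\int_0^T\tr U^u$. Moreover, given $\eta>0$,
\begin{equation}\label{eq:close}
|\partial_t\log J(0,t)-\tr U^u(v)|\le\eta
\end{equation}
on every core geodesic, provided $t$ is large and $\dot\gamma(t)$ is close enough to $v\in K$.

Let $E\subset K$ be $(\eps,T)$-separated. Move the endpoints of its orbit segments to a finite $c\eps$-net in $\cC$. For small $c$, distinct segments give distinct geodesics. Hence $\sum_E(J_T^u)^{-1/2}\le C_{\eps,\eta}e^{\eta T}Z(T-1)$, and \eqref{eq:E} implies (d).

Conversely, let $P(1/2)<-2\eta<0$. If $K=\emptyset$, core geodesics have bounded length and there is nothing to prove. Otherwise fix a small $\eps$, a large $T_0$, and a maximal $(\eps,T_0)$-separated set $E$. Then $\sum_E(J^u_{T_0})^{-1/2}\le e^{-2\eta T_0}$. By compactness there is a large $T_1$ with the following property: a piece of length $T_0$ of a core geodesic, at distance at least $T_1$ from both ends, stays $2\eps$-close to the orbit of some $v\in E$. A geodesic of length in $2T_1+[kT_0,(k+1)T_0)$ thus receives a word $v_1\dots v_k$. By \eqref{eq:close},
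\[
J^{-1/2}\les e^{\eta kT_0}\prod_i J_{T_0}^u(v_i)^{-1/2}.
\]
Two geodesics with the same endpoints and the same word are homotopic up to loops of bounded length at the two ends. So boundedly many geodesics share a word. Summing over words gives $O(e^{-\eta kT_0})$, which proves \eqref{eq:E}.
\end{proof}

For any geodesic $\gamma$, let $\gamma^\flat$ be the core geodesic homotopic to the radial retraction of $\gamma$ onto $\cC$. By \eqref{eq:arc}, $\ell_{\gamma^\flat}=T_\gamma+O(1)$. Define
\[
W_\gamma=\la T_\gamma\ra^p(1+J_{\gamma^\flat})^{-1/2},
\]
where $p$ may increase from line to line. Under \eqref{eq:E} we have, for every $p$,
\begin{equation}\label{eq:W}
\sup_{y,z\in\M}\sum_{\gamma:y\to z}W_\gamma<\infty,\qquad J_\gamma^{-1/2}\les r(y)^{-d/2}W_\gamma\quad\text{if }\ell_\gamma\gtr r(y).
\end{equation}
The first bound holds because $\gamma\mapsto\gamma^\flat$ is injective for fixed endpoints. For the second, Lemma~\ref{lem:mono} gives $J(0,t)\gtr J(0,s)$ for $s\le t$, and so $J(0,t)\gtr r(y)^d$ for $t\gtr r(y)$. If $T_\gamma\ge2$, apply \eqref{eq:hess} with $t$ one unit after the entry into $\cC$ and $b$ the end of the core arc, and use bounded distortion.

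\begin{proof}[Proof of Corollary~\ref{cor:surf}, given Theorem~\ref{thm:main}]
Let $\mathcal K\le0$ be the curvature. Suppose first that no trapped geodesic is flat. We have $(YY')'=Y'^2-\mathcal KY^2\ge0$. By compactness, along trapped geodesics $YY'$ increases by at least $c(Y^2+Y'^2)$ in a fixed time. By the cone criterion $K$ is hyperbolic. Bowen's formula shows that $P(1/2)<0$ is then equivalent to $\dim_HK<2$, see \cite{NZ,BGH}. Since $\Theta\ge1$, the theorem gives the claim.

Now let $\gamma$ be trapped and flat. Since $\mathcal K\le0$, we have $|\mathcal K|\les\dist(\cdot,\gamma)^2$. In polar coordinates $ds^2+J^2d\theta^2$ on the universal cover, centred at $y=\gamma(0)$, let $\gamma$ be the ray $\theta=0$. As long as $J\le2s$ on the sector $s\le S$, $|\theta|\le cS^{-2}$, its points lie within $2c/S$ of $\gamma$, and $\int_0^Ss|\mathcal K|\,ds\les c^2$. For small $c$, Gronwall's inequality and continuity show that $J\le2s$ holds on the whole sector. Thus $\Theta\le2$ on $\{s\ge1,\ |\theta|\le cs^{-2}\}$. This region has infinite area and projects into a compact set $\M'\subset\M$. Hence $\int_{\M'}\sum_{y\to x}\Theta^{-1/2}\,dx=\infty$. So (c) fails, and (b) fails with it.
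\end{proof}

\section{The scattering theory of $H$ for outgoing sources}\label{sec:scatter}

This section uses only Definition~\ref{def:ends}. We need the following part of Mourre theory. Let $B,A$ be self-adjoint, and let all iterated commutators of $A$ with $(B+i)^{-1}$ be bounded. Assume that $\one_I(B)\,i[B,A]\,\one_I(B)\ge\theta\one_I(B)$ for an open interval $I$ and some $\theta>0$. By \cite[Theorem~1.1]{HSS}, for $\varphi\in C_c^\infty(I)$ and every $s$,
\[
\|\one(A\le a+\theta t/2)\,e^{-itB}\varphi(B)\,\one(A\ge a)\|\les\la t\ra^{-s},\qquad t\ge0,\ a\in\R .
\]
Integration in $t$ gives the estimates of \cite{Je} for $\mathcal G=(B-E-i0)^{-1}$, locally uniformly in $E\in I$:
\begin{gather}
\|\la A\ra^{-k-1}\mathcal G^k\la A\ra^{-k-1}\|\les1,\label{eq:M1}\\
\|\one(A\le a)\,\mathcal G\la A-a\ra^{-2}\|\les1,\qquad\|\one(A\le a)\,\mathcal G\,\one(A\ge a+\mu)\|\les\mu^{-s}\quad(\mu\ge1).\label{eq:M2}
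\end{gather}
The part $(1-\varphi(B))\mathcal G$, and the times $t\le\mu^{1/2}$ in the last bound, are handled by commuting with $A$. The estimates are uniform over families with uniform hypotheses, as one sees by taking direct sums.

We first treat bounded frequencies. Let $\M_b$ denote $\M$ with the metric $b^{-2}g$ and the radial function $r/b$, which we again call $r$. Rescaling of this kind at low frequency is used in \cite{BR,BM}.

\begin{lem}\label{lem:low}
For each $r_*\ge1$, the operator $\one_{r\le r_*}R(\lambda)\one_{r\le r_*}$ on $L^2(\M_b)$ exists and is smooth in $\lambda>0$. It is bounded uniformly for $b\ge1$ and for $\lambda$ in compact subsets of $(0,\infty)$.
\end{lem}

\begin{proof}
We claim that for each $r'$ one has $\|\one_{r\le r'}\one_I(H)\|\to0$ as $|I|\to0$. This is to hold uniformly in $b$ and for $I$ in a compact subset of $(0,\infty)$. If not, there are unit vectors $u_j$ on $\M_{b_j}$, with spectral supports shrinking to some $E>0$, whose mass in $r\le r'$ is bounded below. By \eqref{eq:mult} they are uniformly bounded, so their mass in $r\le\eps$ is $O(\eps^n)$. A subsequence therefore converges locally to a nonzero $L^2$ solution of $Hu=Eu$, either on some $\M_b$ or on the limiting cone. The first is impossible because manifolds with conical ends have no positive eigenvalues \cite{IS}. The second is impossible by Bessel's equation. By Caccioppoli's inequality the claim also holds for $\one_{r\le r'}\nabla\one_I(H)$.

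Let $F=\zeta(r/r_*)r^2/2$ and $A'=\frac i2[H,F]$. Then $i[H,A']=2\nabla^*(\nabla^2F)\nabla-\frac12\Delta^2F$. Here $\nabla^2F\ge g/2$ for $r\ge2r_*$, and $|\Delta^2F|\les\la r\ra^{-2}$. The claim gives a uniform Mourre estimate on short intervals. The higher commutators are second order operators with uniformly bounded smooth coefficients supported in $r\ge r_*$. Since $A'$ vanishes on functions supported in $r\le r_*$, the lemma follows from \eqref{eq:M1}.
\end{proof}

Next we introduce a model for the ends of $\M_b$. Acting on half-densities, $H=-\partial_r^2+r^{-2}Q(r)$ in $r\ge\frac18$, where $Q(r)$ is the nonnegative Laplacian of the cross-section plus a bounded potential. On $L^2((0,\infty)\times\Omega)$ let $H_0$ be the Friedrichs extension of
\[
-\partial_r^2+r^{-2}\widetilde Q,\qquad \widetilde Q=\zeta(8r)Q+(1-\zeta(8r))(1-\Delta_{h_\infty}).
\]
Let $R_0(\lambda)$ be its outgoing resolvent, and put $A=-i(r\partial_r+\frac12)$. The operator $r\partial_r\widetilde Q$ vanishes for $r\le\frac18$ and has a small principal symbol. Therefore
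\[
i[H_0,A]=2H_0-r^{-2}(r\partial_r\widetilde Q)\ge H_0-C .
\]
Dilations preserve the form domain, and all iterated commutators are form bounded by $H_0+C$, uniformly in $b$. We can thus fix a large $\Lambda_0$ such that \eqref{eq:M1} and \eqref{eq:M2} hold for $B=\Lambda^{-2}H_0$ and $I=(\frac18,8)$, uniformly in $\Lambda\ge\Lambda_0$. From now on $\lambda\in[\Lambda/2,2\Lambda]$. By \eqref{eq:M1}, elliptic regularity and duality,
\begin{equation}\label{eq:R0poly}
\|\one_{1/4\le r\le r'}\,\partial_\lambda^kR_0\,\one_{1/4\le r\le r'}\|\les(\Lambda r')^{C_k},\qquad r'\ge1,\ \Lambda\ge\Lambda_0 .
\end{equation}

Return to $\M$ and to an arbitrary $\Lambda>0$. Put
\[
b_0=\max(1,\Lambda_0/\Lambda),\qquad b_*=2^{10}.
\]
A smooth dyadic partition splits a function $G$ into pieces $G_b$, $b=b_0,2b_0,4b_0,\dots$. The first is supported in $r\le2b_0$, and the others in $b/2\le r\le2b$. We write $\mu=\Lambda b$. Below, $N$ is a large integer. Implicit constants may depend on $N$, but \emph{exponents denoted by $C$ do not}.

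\begin{defi}\label{def:out}
A family $G(\lambda)\in L^2(\M)$ with compact support is \emph{outgoing} if
\begin{align}
\|(\Lambda\partial_\lambda)^kG_b\|&\les\mu^C&&\text{for }k\le n+1,\label{eq:O1}\\
\|G_b\|&\les\mu^{C-N}&&\text{for }b\le b_*b_0,\label{eq:O2}\\
\|\la A\ra^2G_b\|+\|(\mu+|A|)^N\one(A\le\mu/16)G_b\|&\les\mu^C&&\text{for }b>b_0.\label{eq:O3}
\end{align}
\end{defi}

These conditions are invariant under unitary rescaling. In the next two proofs we pass to $\M_{b_0}$, so that $b_0=1$ and $\Lambda\ge\Lambda_0$. Put $\chi_1=\zeta(2r)$.

\begin{lem}\label{lem:escape}
Let $G$ be outgoing, with this normalization. Put $v_1=0$ and $v_b=R_0G_b$ for $b\ge2$. Then $RG_b=\chi_1v_b+RE_b$, where $E_b$ is supported in $r\le2$ and
\[
\|E_b\|+\|\one_{1/3\le r\le3}\,v_b\|\les\mu^{C-N}.
\]
For $b>b_*$ we also have
\begin{equation}\label{eq:vA}
\|\la A\ra^{-2}v_b\|\les\mu^C,\qquad\|\one(A\le\mu/32)v_b\|\les\mu^{C-N}.
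\end{equation}
\end{lem}

\begin{proof}
Take $E_1=G_1$, and $E_b=-[H,\chi_1]v_b$ for $b\ge2$. By elliptic regularity it suffices to estimate $v_b$. For $b\le b_*$ use \eqref{eq:O2} and \eqref{eq:R0poly}.

Let $b>b_*$. Then \eqref{eq:vA} follows from \eqref{eq:M1}, \eqref{eq:M2} and \eqref{eq:O3}, on splitting $G_b$ at $A=\mu/16$. Let $\chi\in C_c^\infty((\frac14,4))$ equal $1$ on $[\frac13,3]$. The Mellin transform $\hat u(\tau)=\int r^{-1/2-i\tau}u\,dr$ diagonalizes $A$ and turns $\chi$ into convolution with a Schwartz function. Hence \eqref{eq:vA} gives $\|\one(A\le\mu/64)\chi v_b\|\les\mu^{C-N}$.

For $\tau\ge\mu/64\ge32\Lambda$ we use the equation $(H_0-\lambda^2)v_b=0$ on $r<4$. There
\[
r^{i\tau}(H_0-\lambda^2)r^{-i\tau}=\mathcal E+\mathcal D,\qquad\mathcal E=r^{-2}(\tau^2+\widetilde Q)-\lambda^2,
\]
where $\mathcal D$ is a differential operator in $r$ with coefficients $O(\tau)$ on the support of $\chi$. On this support $\mathcal E$ is invertible on $L^2(\Omega)$, and $\|\partial_r^j\mathcal E^{-1}\|\les\tau^{-2}$. For test functions supported there we have $\la v_b,r^{-i\tau}\varphi\ra=-\la v_b,r^{-i\tau}\mathcal D\mathcal E^{-1}\varphi\ra$. Iterating this identity gives $\|\widehat{\chi v_b}(\tau)\|_{L^2(\Omega)}\les\tau^{-N}\mu^C$, which finishes the proof.
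\end{proof}

\begin{prop}\label{prop:pair}
Assume that on $\M$
\begin{equation}\label{eq:poly}
\|\one_{r\le2}R(\lambda)\one_{r\le2}\|\les\lambda^C,\qquad\lambda\ge1 .
\end{equation}
If $N$ is large enough, then for all $\Lambda>0$ and all outgoing $G,G'$,
\[
|(\Lambda\partial_\lambda)^k\la G',R(\lambda)G\ra|\les\Lambda^{-2},\qquad k\le n .
\]
\end{prop}

\begin{proof}
After rescaling, either we are on $\M$ itself or $\Lambda=\Lambda_0$. In both cases $\|\one_{r\le2}R\one_{r\le2}\|\les\Lambda^C$, by \eqref{eq:poly} or by Lemma~\ref{lem:low}. As in \cite{Vo}, we use the identities
\begin{gather*}
R\chi_1=(\chi_1-R[H,\chi_1])R_0,\qquad\chi_1R=R_0(\chi_1+[H,\chi_1]R),\\
R^2=R(1-\chi_1^2)R+(\chi_1-R[H,\chi_1])R_0^2(\chi_1+[H,\chi_1]R).
\end{gather*}
They hold for $\operatorname{Im}\lambda>0$, and between cutoffs they extend to real $\lambda$. Together with \eqref{eq:R0poly} and elliptic regularity, the first two give the case $k=0$ of
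\begin{equation}\label{eq:Rpoly}
\|\one_{r\le2b}\,\partial_\lambda^kR\,\one_{r\le2b}\|\les\mu^{C_k}.
\end{equation}
Since $\partial_\lambda R=2\lambda R^2$, the third gives all $k$ by induction.

By symmetry it suffices to consider $F=\la G'_{b'},RG_b\ra$ with $b'\le b$. We claim that $|F|\les\mu^{C-N}$. If $b\le b_*$, this follows from \eqref{eq:O2} and \eqref{eq:Rpoly}. Otherwise Lemma~\ref{lem:escape} disposes of $\la G'_{b'},RE_b\ra$, and of $\la G'_{b'},\chi_1v_b\ra$ when $b'=1$. Complex conjugation changes $A$ into $-A$. So for $b'\ge2$, \eqref{eq:O3} gives
\[
\|\la A\ra^2\one(A>\mu/32)\overline{G'_{b'}}\|\les\mu^{C-N},
\]
and the claim follows from \eqref{eq:vA}.

By \eqref{eq:O1} and \eqref{eq:Rpoly}, $|(\Lambda\partial_\lambda)^{n+1}F|\les\mu^C$. For large $N$, interpolation gives $|(\Lambda\partial_\lambda)^kF|\les\mu^{-3}\le\Lambda^{-2}b^{-1}$ for $k\le n$. This is summable over $b'\le b$.
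\end{proof}

\section{The truncated parametrix}\label{sec:param}

From here on we assume the hypotheses of Proposition~\ref{prop:kernel}. Let $F_j(s,\lambda)$ be the radial kernel of $j!\,(-\Delta_{\R^n}-(\lambda+i0)^2)^{-j-1}$. For $\lambda s\gtr1$ it equals $e^{i\lambda s}\lambda^{n-2-2j}(\lambda s)^{j-d/2}$ times a symbol of order zero in $\lambda s$. For $\lambda s\les1$ it is $O(\lambda^{n-2-2j}(\lambda s)^{-d})$. Also $\partial_\lambda F_j=2\lambda F_{j+1}$, and $F_N(|\cdot|,1)\in C^N(\R^n)$ for $N\ge n$. On the universal cover, \eqref{eq:transport} gives Hadamard's identity \cite[\S17.4]{Ho}
\[
(H-\lambda^2)\sum_{j=0}^Nu_jF_j(\ell,\lambda)=\delta_y-(\Delta u_N)F_N(\ell,\lambda).
\]
As in \cite{Be,BGH} we shall sum over the sheets of the covering. Before doing so we multiply by
\[
\chi=1-\zeta(2\dot r)\,\zeta\big(r/(2b_*)\big)\,\zeta\big(3\ell/r(y)\big),\qquad \dot r=Xr .
\]
On the support of $\chi$ we have $\dot r\le\frac34$, or $r\le3b_*$, or $\ell\le r(y)/2$. In each case the geodesic from $y$ is admissible, by \eqref{eq:arc}. Lemma~\ref{lem:symbol} then gives $|\nabla^k\chi|\les r^{-k}$.

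If $b_0>1$, we consider only points with $r(y)\ge9b_0$, and we multiply by $\zeta(r/b_0)$ as well. Let $w_y$ be the sum of the resulting function over the sheets. It is supported where $\Lambda^{-1}\les r\les r(y)$. For $\gamma:y\to z$ put
\[
S_\gamma=\Lambda^{n-2}\la\Lambda\ell_\gamma\ra^{-d/2}W_\gamma .
\]

\begin{lem}\label{lem:param}
We have $(H-\lambda^2)w_y=\delta_y+f_y+e_y$. The values of $w_y,f_y,e_y$ at $z$ are sums over admissible $\gamma:y\to z$ of $e^{i\lambda\ell}$ times amplitudes $a^w,a^f,a^e$, where
\begin{equation}\label{eq:amp}
|a^w|\les(1+(\Lambda\ell)^{-d})S_\gamma,\qquad|a^f|\les\frac\Lambda rS_\gamma,\qquad|a^e|\les\frac{\Lambda^2}{(\Lambda r)^N}S_\gamma ,
\end{equation}
with $r=r(z)$. These bounds are stable under $\Lambda\partial_\lambda$. Where $\Lambda\ell\gtr1$, each derivative in $z$ costs a factor $\min(\ell,r)^{-1}$. Everywhere, each of the first $N$ derivatives of $e^{i\lambda\ell}a^e$ in $z$ costs at most a factor $\Lambda$. On the support of $a^f$,
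\begin{equation}\label{eq:suppf}
\dot r\ge\tfrac12,\qquad r\ge2b_*b_0,\qquad\ell\ge r(y)/3 .
\end{equation}
\end{lem}

\begin{proof}
Put the commutator with $\chi$ into $f_y$, and the Hadamard remainder into $e_y$. If $b_0>1$, the commutator with $\zeta(r/b_0)$ also goes into $e_y$, and so does the part of $f_y$ cut out by $1-\zeta(r/(2b_*b_0))$. This is permitted since $\Lambda r\sim1$ on their supports.

For $\ell\le c\,r(y)$, bounded geometry gives $|\nabla^ku_j|\les r^{-2j-k}$. Otherwise $r(y)\les\ell\les r(y)\la T_\gamma\ra$ by \eqref{eq:length}. Lemma~\ref{lem:symbol} and \eqref{eq:W} then give $|\nabla^ku_j|\les\ell^{-j}r^{-j-k}W_\gamma$. All the bounds follow from these and from the properties of $F_j$. The sums converge by \eqref{eq:W}.
\end{proof}

\begin{lem}\label{lem:isout}
The families $\Lambda^{-n/2}\la\Lambda r(y)\ra^{d/2}e^{-i\lambda r(y)}(f_y+e_y)$ are outgoing, uniformly in $y$ and $\Lambda$. Moreover, \eqref{eq:poly} holds.
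\end{lem}

\begin{proof}
On the piece at scale $b$ we have $\la\Lambda r(y)\ra\les\mu\la\Lambda\ell\ra$. By \eqref{eq:length} we also have $\Lambda|\ell-r(y)|\les\mu\la T_\gamma\ra$. This gives \eqref{eq:O1} and the first bound in \eqref{eq:O3}. The contribution of $e_y$ has norm $\les\mu^{C+j-N}$ after $A^j$ is applied, for $j\le N$. So it satisfies \eqref{eq:O2} and \eqref{eq:O3}.

The function $f_y$ does not contribute to \eqref{eq:O2}. In its Mellin transform the phase is $\lambda\ell-\tau\log r$. For $\tau\le\mu/16$, \eqref{eq:suppf} gives
\[
r\partial_r(\lambda\ell-\tau\log r)=\lambda r\dot r-\tau\ge\mu/8-\tau\gtr\mu+|\tau|,
\]
and the higher derivatives in $r\partial_r$ are $O(\mu)$. Integration by parts proves \eqref{eq:O3}.

For \eqref{eq:poly}, let $\Lambda\ge\Lambda_0$ and $\mathcal N=\|\one_{r\le2}R\one_{r\le2}\|$. This is finite by Lemma~\ref{lem:low}. If $u$ is a unit vector supported in $r\le2$, then
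\[
Ru=\int w_y\,u(y)\,dy-R\int(f_y+e_y)\,u(y)\,dy .
\]
The first term has norm $\les\Lambda^C$ by Schur's test. The last integral is outgoing and is supported in a fixed compact set. Lemma~\ref{lem:escape} and \eqref{eq:R0poly} therefore give $\mathcal N\les\Lambda^C+\Lambda^{C-N}\mathcal N$. With $N>C$ this proves \eqref{eq:poly} for large $\lambda$. Lemma~\ref{lem:low} covers the remaining $\lambda$.
\end{proof}

We now fix $N\ge n+2$ so large that Proposition~\ref{prop:pair} applies.

\section{The oscillatory integral estimates}\label{sec:osc}

With $\Phi,\alpha$ and $\nu\ge1$ as in Proposition~\ref{prop:kernel}, and $t$ of either sign, put
\[
\cT F=\int e^{-it\Phi(\lambda)}\beta(\lambda/\Lambda)\,\lambda F(\lambda)\,d\lambda .
\]

\begin{lem}\label{lem:T}
Let $L\ge0$ and $|(\Lambda\partial_\lambda)^ka|\le\Lambda^{n-2}\la\Lambda L\ra^{-d/2}$ for $k\le n$. Then
\[
|\cT(e^{i\lambda L}a)|\les\Lambda^n\nu^{-\alpha}\kappa(\nu/\la\Lambda L\ra).
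\]
\end{lem}

\begin{proof}
The trivial bound is $\Lambda^n\la\Lambda L\ra^{-d/2}$. If $\Lambda L\sim\nu$, it suffices for $\Phi=\lambda$, and for $\Phi=\lambda^2$ van der Corput's lemma gains $\nu^{-1/2}$. Otherwise $n$ integrations by parts gain $(\nu+\Lambda L)^{-n}$. This is enough, since $n\ge\alpha+1$.
\end{proof}

The next lemma handles the diffracted waves. No relation is assumed between $\eps$ and the higher derivatives of the phase.

\begin{lem}\label{lem:convex}
Let $\phi$ be real on $\{|u|<2\}\subset\R^d$, and let $a$ be supported in $\{|u|\le1\}$. Assume that $\phi'$ and $a$ are bounded in $C^\infty$. Let $0<\eps\les1$ and $\mu\gtr1$. Suppose that the eigenvalues $e_1\le e_2\le\dots$ of $\phi''$ satisfy everywhere
\begin{equation}\label{eq:convex}
e_1\ge c\eps-C|\phi'|,\qquad e_2\ge c-C|\phi'|\quad(\text{if }d\ge2).
\end{equation}
Then
\[
\Big|\int e^{\pm i\mu\phi}a\,du\Big|\les\mu^{-\frac{d-1}2}(\mu\eps)^{-\frac12}.
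\]
If $d=1$ and $|\phi'|\gtr\eps$ on $[-1,1]$, the integral is $O((\mu\eps)^{-1})$.
\end{lem}

\begin{proof}
Let $d=1$. Where $\phi'\ge0$ we have $(e^{Cu}\phi')'\gtr\eps$, and where $\phi'\le0$ we have $(e^{-Cu}\phi')'\gtr\eps$. So there is a point $u_0$, either the only zero of $\phi'$ or an endpoint, such that
\begin{equation}\label{eq:lin}
|\phi'(u)|\gtr\eps|u-u_0| .
\end{equation}
On each side of $u_0$, the function $1/\phi'$ is $e^{\pm Cu}$ times a monotone function. One integration by parts therefore bounds the integral over an interval by $C/(\mu\inf|\phi'|)$. This gives the last claim. It also gives the first, after we remove the set $|u-u_0|\le(\mu\eps)^{-1/2}$.

Let $d\ge2$ and localize to small balls. Where $|\phi'|$ is bounded below by a small constant, the integral is $O(\mu^{-d})$. On the other balls choose orthogonal coordinates $(u',s)\in\R^{d-1}\times\R$ with $\phi''_{u'u'}\gtr1$. The implicit function theorem gives a curve $u'(s)$ on which $\phi'_{u'}=0$. Stationary phase in $u'$ leaves $\mu^{-(d-1)/2}\int e^{\pm i\mu\psi}\tilde a\,ds$, where $\psi(s)=\phi(u'(s),s)$ and $\tilde a$ is bounded in $C^1$. Along the curve $|\phi'|=|\psi'|$, and $\psi''=\phi''(v,v)$ with $v=(\partial_su',1)$. Hence $\psi''\ge c\eps-C|\psi'|$, and the case $d=1$ applies.
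\end{proof}

We can now estimate the middle term of \eqref{eq:three}.

\begin{lem}\label{lem:middle}
Suppose that $w_x,w_y$ are defined and that $r(x)\les r(y)$. Then
\[
|\cT\la w_x,f_y+e_y\ra|\les\mathcal B:=\Lambda^n\nu^{-\alpha}\kappa(\nu/\la\Lambda r(y)\ra).
\]
\end{lem}

\begin{proof}
The pairing is an integral in $z$ of a sum over admissible $\gamma:y\to z$ and $\gamma':x\to z$. Denote their lengths by $\ell,\ell'$. The phase is $\lambda L$ with $L=\ell+\ell'$, and
\[
r(y)-r(z)\le L\les r(y)\la T_\gamma\ra\la T_{\gamma'}\ra .
\]
Note that $\kappa(ss')\le\kappa(s)/\kappa(s')$.

For $e_y$, apply Lemma~\ref{lem:T} at each $z$, using $\la\Lambda\ell\ra\la\Lambda\ell'\ra\gtr\la\Lambda L\ra$. By \eqref{eq:amp} and \eqref{eq:W} the result is at most a constant times
\[
\mathcal B\int_{\Lambda r\gtr1}\big(1+(\Lambda\dist(x,z))^{-d}\big)(\Lambda r)^{1-N}\Lambda^n\,dz\les\mathcal B .
\]
On the support of $a^f$ we have $L\ge r(y)/3$. The same argument therefore treats the part of $\la w_x,f_y\ra$ where $\Lambda\dist(x,z)\les1$.

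For the rest we use a partition of unity subordinate to balls $B=B(z_B,c\delta)$ of bounded overlap, where
\[
b=r(z_B),\qquad\delta=\min(b,\dist(x,z_B)),\qquad\mu=\Lambda\delta\gtr1 .
\]
There are $O(1)$ balls for each dyadic value of $\delta$. Fix $B$ and branches $\gamma,\gamma'$ over $B$ which contribute. They are admissible over a fixed dilate $B^*$ of $B$. Put $\eps=\delta/\ell'(z_B)$ and $L_B=L(z_B)$. Use normal coordinates $u$ at $z_B$, rescaled by $\delta$, with last axis along $\nabla\ell$. By Lemma~\ref{lem:symbol}, the derivatives of $L/\delta$ in $u$ are bounded. By \eqref{eq:amp}, the contribution of $(B,\gamma,\gamma')$ to the pairing is
\[
\frac\delta b\,S_\gamma W_{\gamma'}\,(\mu\eps)^{d/2}\int e^{i\lambda L}a(\lambda,u)\,du .
\]
Here $a$ is \emph{normalized}: it is supported over $B$, and it is bounded with all derivatives in $u$ and $\lambda/\Lambda$.

We shall find numbers $\eta=\eta(B,\gamma,\gamma')$ such that
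\begin{equation}\label{eq:eta}
(\mu\eps)^{d/2}\Big|\int e^{i\lambda\widetilde L}a\,du\Big|\les\eta,\qquad\qquad\sum_{B,\gamma,\gamma'}\frac\delta b\,\eta\,W_\gamma W_{\gamma'}\les1 .
\end{equation}
The first bound is to hold for all normalized $a$, all $|\lambda|\sim\Lambda$, and both phases $\widetilde L=L$ and $\widetilde L=L^2/(2L_B)$.

To see that this suffices, repeat the proof of Lemma~\ref{lem:T}. If $\Lambda L_B\not\sim\nu$, integrate by parts in $\lambda$. This produces $(\nu+\Lambda L_B)^{-n}$ times a normalized amplitude, to which \eqref{eq:eta} applies for each $\lambda$. If $\Lambda L_B\sim\nu$ and $\Phi=\lambda$, apply \eqref{eq:eta} directly. If $\Lambda L_B\sim\nu$ and $\Phi=\lambda^2$, absorb $\beta(\lambda/\Lambda)\lambda/\Lambda$ into $a$ and write
\[
\int e^{-it\lambda^2+i\lambda L}a(\lambda,u)\,d\lambda=e^{iL^2/4t}\int e^{-it\sigma^2}a\Big(\sigma+\frac L{2t},u\Big)\,d\sigma .
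\]
The derivatives of $L/(t\Lambda)$ in $u$ are bounded. By van der Corput's lemma, the last integral is thus $|t|^{-1/2}$ times a normalized amplitude. Now use \eqref{eq:eta} with the second phase and $\lambda=L_B/(2t)$. In all cases the contribution is $\les\mathcal B\,(\delta/b)\,\eta\,W_\gamma W_{\gamma'}$, as required.

It remains to prove \eqref{eq:eta}. The second phase has gradient $(L/L_B)\nabla L$ and Hessian at least $(L/L_B)\nabla^2L$. So the bounds below for $L$ carry over to it. Fix a small constant $c_1$, and take the constant in the radius of the balls much smaller.

\smallskip
\underline{Case 1:} $|\nabla L(z_B)|\ge c_1$.

\smallskip
The phase is nonstationary and we may take $\eta=1/\mu$. Since $\sum_B1/\mu\les1$, these terms have a bounded sum by \eqref{eq:W}.

\smallskip
\underline{Case 2:} $|\nabla L(z_B)|<c_1$.

\smallskip
On $B^*$ the unit vectors $v=\nabla\ell$ and $v'=-\nabla\ell'$ are close to each other and to the last axis. By \eqref{eq:suppf}, they and all directions between them have $\dot r\ge\frac14$. So $\gamma'$, reversed, is an outgoing arc, and $\ell'\sim r(x)-r(z)\sim\dist(x,z)$.

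Let $\phi$ be the restriction of $L/\delta$ to a slice $u_n=\mathrm{const}$. We verify \eqref{eq:convex}. Since $\nabla L=v-v'$ is orthogonal to $v+v'$, we have $|\nabla L|\sim|\phi'|$.

For a direction $\omega$ between $v$ and $v'$, let $V(\omega)$ be the Hessian at $z$ of the distance, in the universal cover, from $\exp_z(\ell'\omega)$. Thus $\nabla^2\ell'=V(v')$. On a normal vector $\xi$, the form $V(\omega)$ is the minimum of $\int_0^{\ell'}(|Y'|^2-\cR Y\cdot Y)\,ds$ over $Y(0)=\xi$, $Y(\ell')=0$. The minimizer is $O(|\xi|)$ by Lemma~\ref{lem:mono}. Let $\omega$ turn at unit speed. By \eqref{eq:arc} and Gronwall's inequality, the point at distance $s$ moves at speed $O(s)$. A parallel frame there turns at speed $O(\log(2r/b))$. Hence the matrix of $\cR$ changes at the rate $O(r^{-2}\log(2r/b))$, whose integral in $s$ is $O(1/b)$. It follows that $V(v')-V(v)=O(|\nabla L|/b)$.

The Christoffel symbols contribute $O(|\phi'|)$ as well. Up to such errors, $\phi''$ is therefore the restriction to the slice of
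\[
\delta\big(\nabla^2\ell+V(v)\big).
\]
This form annihilates $v$. On $v^\perp$ it is $\delta(U_0+U_{\ell+\ell'})(\ell)$, computed along $\gamma$ prolonged by the length $\ell'$. By \eqref{eq:hess}, its least eigenvalue on $v^\perp$ is $\gtr\eps$.

Suppose that $d\ge2$ and that its second eigenvalue on $v^\perp$ tends to zero along a sequence of configurations. Then $\eps\to0$, so $\delta\sim b$ and $\ell'/b\to\infty$. Also $\ell/b\to\infty$, because $\ell\gtr r(y)\gtr r(x)\gtr\ell'$. The prolonged geodesics stay in $r\gtr b$. After rescaling by $b$, a subsequence converges to a complete geodesic of a dilate of $\M$ or of the limiting cone. Extend two orthonormal eigenvectors to broken Jacobi fields vanishing at both endpoints. They are uniformly bounded by Lemma~\ref{lem:mono}, and the jumps of their rescaled derivatives tend to zero. The limits are two independent bounded Jacobi fields, contrary to Definition~\ref{def:nondeg}. This proves \eqref{eq:convex}.

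Lemma~\ref{lem:convex}, applied on each slice, now allows $\eta=\eps^{(d-1)/2}\les1$. The balls with $b\ge r(x)/4$ have $b\sim r(x)$, and so $\sum\delta/b\les1$ over them. For the other balls, $\delta\sim b$ and $\eps\sim b/r(x)$. If $d\ge2$, the sum of $\eta$ over these is geometric, and \eqref{eq:eta} follows.

Finally let $d=1$ and $b<r(x)/4$. Fix a small $c_2>0$. If $|\nabla L|\ge c_2\eps$ on $B$, the last claim of Lemma~\ref{lem:convex} and the trivial bound allow
\[
\eta=\kappa(\mu\eps)^{1/2}\sim\kappa\big(\Lambda b^2/r(x)\big)^{1/2}.
\]
This has a bounded sum over dyadic $b$. Otherwise \eqref{eq:lin} shows that $L$ has a critical point in $B^*$. There $\gamma$ and $\gamma'$ join to form an unbroken geodesic $\Gamma:y\to x$ with $\min_\Gamma r\sim b$. Given $\Gamma$, there are thus $O(1)$ choices of $B$. There are $O(1)$ choices of $\gamma'$, since it avoids the core. The homotopy class of $\gamma$ is then determined. Bounded distortion gives $W_\gamma W_{\gamma'}\les W_\Gamma$. With $\eta=1$, these terms contribute $\les\sum_\Gamma W_\Gamma\les1$. This proves \eqref{eq:eta}.
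\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kernel}]
Let $\hat\psi\ge0$ be smooth, even, nonzero and supported in $[-\frac12,\frac12]$. Then $\psi>0$ on $[-2,2]$. Put
\[
p=\psi(\sqrt H/\Lambda)\delta_{y_0},\qquad p'=\psi(\sqrt H/\Lambda)\delta_{x_0}.
\]
These functions are real and are $O(\Lambda^n)$ by \eqref{eq:mult}. They are supported within distance $1/\Lambda$ of $y_0$ and $x_0$ respectively. Replace $\beta$ by $\beta/\psi^2$. By Stone's formula it suffices to bound $\cT\la p',Rp\ra$ by \eqref{eq:goal}, for both signs of $t$.

If $b_0>1$ and $r(y_0)\le10b_0$, set $w=0$ and $G=-p$. Otherwise set
\[
w=\int w_y\,p(y)\,dy,\qquad G=\int(f_y+e_y)\,p(y)\,dy .
\]
Define $w',G'$ from $p'$ in the same way. The function $w$ has compact support and satisfies $(H-\lambda^2)w=p+G$. Hence $Rp=w-RG$, and likewise $Rp'=w'-RG'$. This gives the rigorous form of \eqref{eq:three},
\[
\la p',Rp\ra=\la p',w\ra-\la w',G\ra+\la G',RG\ra .
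\]

In the first term apply Lemma~\ref{lem:T} to each geodesic. Its length is either $\dist(x,y)$, or lies between $c\,r(y)$ and $C\,r(y)\la T_\gamma\ra$. The singularity in \eqref{eq:amp} is integrable, and moving $x,y$ by $1/\Lambda$ changes \eqref{eq:goal} by a bounded factor. So \eqref{eq:W} gives the desired bound.

The second term vanishes if $w'=0$. Otherwise, since $r(x_0)\le r(y_0)$, it is an average of the pairings estimated in Lemma~\ref{lem:middle}.

For the third term, note that $\Lambda^{-n/2}\la\Lambda r(y_0)\ra^{d/2}e^{-i\lambda r(y_0)}G$ is outgoing. This follows from Lemma~\ref{lem:isout} unless $G=-p$. In that case $\mu\sim1$ on the support, and we use $\|H^kp\|\les\Lambda^{2k+n/2}$ and elliptic regularity. The same holds for $G'$. By Proposition~\ref{prop:pair}, $\la G',RG\ra=e^{i\lambda L}a$ with $L=r(x_0)+r(y_0)$, where $a$ is a bounded multiple of an amplitude as in Lemma~\ref{lem:T}. Since $L\sim r(y_0)$, that lemma gives the bound \eqref{eq:goal}. This proves the proposition, and with it Theorem~\ref{thm:main}.
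\end{proof}

\begin{thebibliography}{HSTZ}

\bibitem[Be]{Be} P. B\'erard, \emph{On the wave equation on a compact Riemannian manifold without conjugate points}, Math. Z. 155 (1977).

\bibitem[BM]{BM} J.-M. Bouclet and H. Mizutani, \emph{Global in time Strichartz inequalities on asymptotically flat manifolds with temperate trapping}, arXiv:1602.06287.

\bibitem[BR]{BR} J.-M. Bouclet and J. Royer, \emph{Sharp low frequency resolvent estimates on asymptotically conical manifolds}, arXiv:1401.4316.

\bibitem[BD]{BD} J. Bourgain and S. Dyatlov, \emph{Spectral gaps without the pressure condition}, Ann. of Math. 187 (2018).

\bibitem[BGH]{BGH} N. Burq, C. Guillarmou and A. Hassell, \emph{Strichartz estimates without loss on manifolds with hyperbolic trapped geodesics}, Geom. Funct. Anal. 20 (2010).

\bibitem[Eb]{Eb} P. Eberlein, \emph{When is a geodesic flow of Anosov type? I}, J. Differential Geom. 8 (1973).

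\bibitem[Ho]{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators III}, Springer, 1985.

\bibitem[HSTZ]{HSTZ} X. Huang, C. D. Sogge, Z. Tao and Z. Zhang, \emph{Lossless Strichartz and spectral projection estimates on unbounded manifolds}, preprint, 2025.

\bibitem[HSS]{HSS} W. Hunziker, I. M. Sigal and A. Soffer, \emph{Minimal escape velocities}, Comm. Partial Differential Equations 24 (1999).

\bibitem[Ik]{Ik} M. Ikawa, \emph{Decay of solutions of the wave equation in the exterior of several convex bodies}, Ann. Inst. Fourier 38 (1988).

\bibitem[IS]{IS} K. Ito and E. Skibsted, \emph{Absence of embedded eigenvalues for Riemannian Laplacians}, Adv. Math. 248 (2013).

\bibitem[Je]{Je} A. Jensen, \emph{Propagation estimates for Schr\"odinger-type operators}, Trans. Amer. Math. Soc. 291 (1985).

\bibitem[JZ1]{JZ1} Q. Jia and J. Zhang, \emph{Pointwise dispersive estimates for Schr\"odinger and wave equations in a conical singular space}, arXiv:2411.16029.

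\bibitem[JZ2]{JZ2} Q. Jia and J. Zhang, \emph{The effect of geometric focusing on dispersive estimates for the Schr\"odinger and wave equations}, arXiv:2606.09280.

\bibitem[MF]{MF} V. P. Maslov and M. V. Fedoriuk, \emph{Semi-classical approximation in quantum mechanics}, Reidel, 1981.

\bibitem[NZ]{NZ} S. Nonnenmacher and M. Zworski, \emph{Quantum decay rates in chaotic scattering}, Acta Math. 203 (2009).

\bibitem[SSS1]{SSS1} W. Schlag, A. Soffer and W. Staubach, \emph{Decay for the wave and Schr\"odinger evolutions on manifolds with conical ends, Part I}, arXiv:0801.1999.

\bibitem[SSS2]{SSS2} W. Schlag, A. Soffer and W. Staubach, \emph{Decay for the wave and Schr\"odinger evolutions on manifolds with conical ends, Part II}, arXiv:0801.2001.

\bibitem[Vo]{Vo} G. Vodev, \emph{Semi-classical resolvent estimates and regions free of resonances}, Math. Nachr. 287 (2014).

\bibitem[Zh]{Zh} Z. Zhang, \emph{Strichartz and spectral projection estimates on asymptotically conic manifolds}, arXiv:2605.07629.

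\end{thebibliography}

\end{document}
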